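\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{repA}{Theorem \ref{thm:vr}}
\newtheorem*{repB}{Theorem \ref{thm:chevet}}
\newtheorem*{repC}{Theorem \ref{thm:structure}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MI}{\mathcal{I}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ms}{M^{\ast}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\vr}{vr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\renewcommand{\labelenumi}{(\roman{enumi})}

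\begin{document}

\title{On the volume ratio of two convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the volume ratio of any two convex bodies in $\R^n$ is at most $C\sqrt{n\log\log n}$. The best previous bound was $C\sqrt{n\log n}$, and no bound of order smaller than $\sqrt n$ is possible. We use the mean width of log-concave functions to choose a position for the bodies, and in this position we prove a sharp small ball version of Chevet's inequality.
\end{abstract}
\maketitle

\section{Introduction and definitions}

One of the aims of V. Milman's ``geometrization of probability'' is to use notions defined for log-concave functions in order to learn something new about convex bodies. In \cite{Ro}, L. Rotem studied the mean width of a log-concave function and used it to bound a functional volume ratio. Here we apply the same mean width to the volume ratio problem for bodies.

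If $K,L\subseteq\R^n$ are convex bodies, their \emph{volume ratio} is
\[
\vr(K,L)=\inf\left\{\left(\frac{|K|}{|TL|}\right)^{\frac1n}:\ T\text{ is affine and }TL\subseteq K\right\}.
\]
When $L$ is the Euclidean ball $D$ this is the classical volume ratio of $K$. It is at most $C\sqrt n$, and has this order for the cube (see \cite{Ba}). A well known problem asks whether $\vr(K,L)\le C\sqrt n$ for \emph{all} $K$ and $L$. In 2002 A. Giannopoulos and M. Hartzoulaki \cite{GH} proved the bound $C\sqrt n\log n$. After the recent work on optimal mean width estimates (\cite{BK,Bi,PP}), D. Galicer, M. Merzbacher and D. Pinasco \cite{GMP} improved it to $C\sqrt{n\log n}$.

Both proofs take $T$ to be a typical random matrix and estimate its norm by Chevet's inequality, and $\sqrt{n\log n}$ is the limit of this method. Indeed, if $K$ is the cube and $L$ is the cross-polytope, the relevant norm is the largest entry of the matrix, and a typical Gaussian matrix loses a factor of $\sqrt{\log n}$ compared with a Hadamard matrix. Our main result passes this barrier:

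\begin{thm}\label{thm:vr}
For every $n\ge3$ and all convex bodies $K,L\subseteq\R^n$,
\[
\vr(K,L)\le C\sqrt{n\log\log n}.
\]
\end{thm}

This determines the largest volume ratio up to a factor of $\sqrt{\log\log n}$. We do not know how to remove this factor.

To describe the proof we need some definitions. We write $g$ for a standard Gaussian vector, $\gamma_n$ for its law, $G(x)=e^{-|x|^2/2}$, and $w(S)=\E\sup_{s\in S}\langle g,s\rangle$. The support function of a log-concave function $f$ is $h_f(x)=\sup_y(\langle x,y\rangle+\log f(y))$, and its \emph{mean width} is
\[
\ms(f)=\frac2n\int h_f\,d\gamma_n .
\]
This definition is from \cite{Ro}, where it is shown to agree with an earlier one of B. Klartag and V. Milman \cite{KM}. If $K$ is a convex body and $f=Ge^{-\lambda h_K}$, then $h_f(x)=\frac12\dist(x,\lambda K)^2$.

\begin{defn}
An origin-symmetric convex body $K\subseteq\R^n$ is \emph{regular} if $D\subseteq K$ and for every $\lambda\ge1$
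\[
\ms\left(Ge^{-\lambda h_K}\right)=\frac1n\,\E\dist(g,\lambda K)^2\le e^{-\lambda^2}.
\]
\end{defn}

The model example is the cube $[-2,2]^n$. In section \ref{sec:regular} we check that every symmetric body has a regular linear image of volume at most $C^n$.

For an $n\times n$ matrix $Z$ put $\|Z\|_{K,L}=\sup\{\langle Zs,t\rangle:\ s\in K^\circ,\,t\in L^\circ\}$, and let $\Gamma$ be a matrix of independent standard Gaussians. For regular bodies Chevet's inequality gives $\E\|\Gamma\|_{K,L}\le C\sqrt{\log n}$. We bound from below the probability that this norm is much smaller:

\begin{thm}\label{thm:chevet}
Let $n\ge16$ and let $K,L\subseteq\R^n$ be regular. Then for every $\lambda\ge\sqrt{\log\log n}$
\[
\PP\left(\|\Gamma\|_{K,L}\le C\lambda\right)\ge\exp\left(-n^2e^{-\lambda^2}\right).
\]
\end{thm}

For two cubes we are looking at the maximum of $n^2$ independent Gaussians, so the estimate is sharp for every such $\lambda$, up to the value of $C$.

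Theorems \ref{thm:vr} and \ref{thm:chevet} are proved in section \ref{sec:vr}. When $K^\circ$ has few extreme points one can treat them one at a time using a correlation inequality, an idea which goes back to E. Gluskin \cite{Gl}. In section \ref{sec:structure} we show that the part of $K^\circ$ which Chevet's inequality cannot handle is always generated by few vectors:

\begin{thm}\label{thm:structure}
Let $n$ be large enough, let $K\subseteq\R^n$ be regular, and let $k$ be an integer with $\log^4n\le k\le n^{1/500}$. Then
\[
K^\circ\subseteq C\conv\{\pm v_j\}+(D\cap E)+S_0,
\]
where
\begin{enumerate}
\item the $v_j$ are finitely many vectors in $D$ with $\sum_jk^{-1/|v_j|^2}\le n/k^4$;
\item $E$ is a subspace with $\dim E\le n/k^4$;
\item $S_0$ is a symmetric set with $S_0\subseteq\frac{C}{\sqrt{\log n}}D$ and $w(S_0)\le C\sqrt{\log n}$.
\end{enumerate}
\end{thm}

The difficulty is that the $v_j$ may lie far outside $K^\circ$. For example, if $K^\circ$ is generated by the averages of $q$ distinct signed coordinate vectors, the natural choice is the coordinate vectors themselves. We have to find such hidden coordinates for an arbitrary body. This is done in section \ref{sec:sums}, which contains the main new argument.

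Throughout, $c,C,C_0,\ldots$ are positive universal constants, $P_F$ is the orthogonal projection onto $F$, and inequalities between symmetric matrices are in the positive semi-definite order. We made no attempt to optimize the powers of $k$. Classical facts used without a reference can be found in \cite{AGM} or \cite{LT}.

\section{The regular position}\label{sec:regular}

We use the position of maximal Gaussian measure, studied by S. Bobkov \cite{Bo}, and R. Eldan's stochastic localization \cite{El}. The method of this section is that of \cite{EL,BK,PP}. We give the proof because we need the conclusion in this particular form.

\begin{prop}\label{prop:regular}
Every origin-symmetric convex body has a regular linear image $K$ with $|K|^{1/n}\le C$.
\end{prop}

\begin{proof}
Among the linear images of volume $1$ choose $K$ with maximal Gaussian measure. By Milman's theorem on the existence of an $M$-position, $\gamma_n(K)\ge e^{-Cn}$. Let $\nu$ be $\gamma_n$ conditioned on $K$. Differentiating $\gamma_n(e^{tB}K)$ for traceless $B$, we see that the covariance of $\nu$ is $\alpha\Id$ for some $\alpha$. The density of $\nu$ is at most $e^{Cn}$ and $\nu(\sqrt{2\alpha n}D)\ge\frac12$, so $\alpha\ge c$. Also $h_K^2\ge\alpha$ on the sphere, so $\sqrt\alpha D\subseteq K$.

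Let $\nu_t$ be the stochastic localization of $\nu$, with barycenter $a_t\in K$ and covariance $A_t$. Then $a_0=0$ and (see \cite[Section 2]{BK})
\[
da_t=A_t\,dB_t,\qquad dA_t=\sum_iH_{e_i}\,dB_{i,t}-A_t^2\,dt,
\]
where $H_v=\int\langle x-a_t,v\rangle(x-a_t)^{\otimes2}d\nu_t$. Each $\nu_t$ is more log-concave than $\gamma_n$, so it satisfies the Poincar\'e inequality with constant $1$. Hence $A_t\le\Id$, and in particular $\alpha\le1$. Applying the same inequality to the quadratic form of $H_v$ gives $\|H_v\|_\HS^2\le2|v|\|H_v\|_\HS$. By the symmetry of the third moments this means that $\sum_iH_{e_i}^2\le4\Id$.

The second derivative of $\tr e^{A}$ in the direction $H$ is at most $\tr(e^AH^2)$. So for $b\ge1$ It\^o's formula gives
\[
\frac{d}{dt}\E\tr e^{-bA_t}\le(b+2b^2)\,\E\tr e^{-bA_t},\qquad\E\tr e^{b(\alpha/2-A_t)}\le ne^{-b\alpha/2+3b^2t}.
\]
Fix $\lambda\ge1$ and take $t=\alpha^2/(48\lambda^2)$ and $b=\alpha/(12t)$. We get that for all $s\le t$ the expected number of eigenvalues of $A_s$ below $\alpha/2$ is at most $ne^{-\lambda^2}$. Therefore $\tilde a_t=\int_0^t\max(A_s,\frac\alpha2)\,dB_s$ satisfies
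\[
\E\dist(\tilde a_t,K)^2\le\E|\tilde a_t-a_t|^2\le\frac{\alpha^2t}{4}\,ne^{-\lambda^2}.
\]
For the convex function $\varphi=\dist(\cdot,K)^2$ we have $\E\varphi(\frac\alpha2B_t)\le\E\varphi(\tilde a_t)$. Indeed, the functions $\varphi_r(x)=\E\varphi(x+\frac\alpha2B_r)$ are convex, so $\varphi_{t-s}(\tilde a_s)$ is a submartingale by It\^o's formula. After rescaling, $\E\dist(g,14\alpha^{-2}\lambda K)^2\le ne^{-\lambda^2}$. Hence $14\alpha^{-2}K$ is regular.
\end{proof}

\begin{lem}\label{lem:regular}
Let $n\ge16$, let $K\subseteq\R^n$ be regular, and let $\lambda\ge1$. Then:
\begin{enumerate}
\item $w(pK^\circ\cap rD)\le\lambda p+r\sqrt n\,e^{-\lambda^2/2}$ for all $p,r>0$. In particular $w(K^\circ)\le2\sqrt{\log n}$.
\item $\gamma_n(2\lambda K)\ge\exp(-Ce^{-\lambda^2}n\log n)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), note that $\langle g,y\rangle\le\lambda p+r\dist(g,\lambda K)$ whenever $y\in pK^\circ\cap rD$.

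For (ii) put $q=ne^{-\lambda^2}$. If $q\le\frac12$, Markov's inequality gives $\gamma_n(\lambda K+D)\ge1-q\ge e^{-2q}$. Otherwise we use $\gamma_n(\lambda K+\sqrt{2q}D)\ge\frac12$. By (i) and the dual Sudakov inequality, this set is covered by $e^{Cq\log n}$ translates of $2\lambda K$, and each of them has measure at most $\gamma_n(2\lambda K)$.
\end{proof}

\section{Sums of small entropy}\label{sec:sums}

Our goal in this section is an inverse theorem: if sums of many independent copies of a random vector have a short description, then the vector itself is close to a short sum of vectors from a small list. We write $H$ for Shannon entropy and $\MI$ for mutual information.

\begin{defn}
Let $\xi$ be a random vector with finitely many values. Let $x=u\xi$, where $u$ is uniform on $[-1,1]$ and independent of $\xi$. Let $x_j=u_j\xi_j$ be independent copies of $x$, and put $W_p=x_1+\dots+x_p$. We say that $\xi$ is \emph{$(p,\rho,h)$-compressible} if $W_p$ can be coupled with a discrete random vector $V$ such that
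\[
\E|W_p-V|\le\rho\sqrt p,\qquad H(V)\le hp.
\]
A \emph{dictionary} is a countable family $\A$ of vectors, called \emph{atoms}, each with a weight $\omega(a)>0$.
\end{defn}

\begin{prop}\label{prop:inverse}
For every $0<\theta<1$ there exist $0<\rho<1$ and $k_0$ with the following property. Let $k\ge\max(k_0,\log n)$ and $m\ge k^2$ be integers, let $N=k^{10}m$, and let $1\le h\le k$. Assume that $\xi\in\R^n$ satisfies $|\xi|\le k$ and $\E|\xi|^2\le1$, and is $(p,\rho,h)$-compressible for both $p=m$ and $p=N$.

Then there are a subspace $F$ of codimension at most $k^{415}m$, a dictionary $\A$ in $F$ with
\[
\omega\ge\log k,\qquad\sum_{a\in\A}e^{-\omega(a)}\le m,
\]
and for every value of $\xi$ a finite subfamily $\A(\xi)$ with sum $\hat\xi$, such that:
\begin{enumerate}
\item $|P_F\xi-\hat\xi|\le|\xi|$ and $\E|P_F\xi-\hat\xi|^2\le\theta^2$.
\item $\E\sum_{a\in\A(\xi)}\omega(a)\le C_0h$ and $\E\sum_{a\in\A(\xi)}|a|^2\le8$.
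\end{enumerate}
The constant $C_0$ does not depend on $\theta$.
\end{prop}

To see the idea, suppose that $\xi$ is a random sparse vector. The sum $\sum x_j$ can then be regrouped as another sum $\sum z_i$ of sparse vectors, and $x_1$ shares single coordinates with a few of the $z_i$. Take two independent regroupings. If $z_i$ and $z'_l$ share the same coordinate with $x_1$, we recover this coordinate as $Q(z_i)z_l'$, where $Q(z)$ is the projection onto the support of $z$. In general there are no coordinates, and we will obtain a substitute for $Q(z)$ from the derivative of a nearest point map.

We start with two general lemmas.

\begin{lem}\label{lem:few}
Let $k\ge2$ and $\beta>0$. Let $\mathbf z=(z_1,\dots,z_m)$ be independent with law $\mu$, and let $y$ be a random element with $\MI(y;\mathbf z)\le\kappa$. Let $v(y,z)\in\R^n$ satisfy, for every fixed $y$,
\[
m\int|v|^2d\mu\le\frac{\beta^2}k,\qquad m\left|\int v\,\mathbf 1_{|v|\le\beta}\,d\mu\right|\le\beta .
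\]
Then the set $I=\{i:|v(y,z_i)|>\beta\}$ satisfies
\[
\E|I|\le\frac{\kappa+1}{\log k},\qquad\E\Big|\sum_{i\notin I}v(y,z_i)\Big|\le C\beta(\kappa+1).
\]
\end{lem}

\begin{proof}
Let $\tilde\E$ be the expectation under which $y$ and $\mathbf z$ are independent. The Gibbs variational principle gives $\E\varphi\le\kappa+\log\tilde\E e^\varphi$ for every $\varphi\ge0$. Since $\mu(|v|>\beta)\le\frac1{km}$ we have $\tilde\E k^{|I|}\le e$, and the first claim follows. Under $\tilde\E$ and given $y$, the sum $X=\sum_{i\notin I}v(y,z_i)$ has independent terms bounded by $\beta$, total variance at most $\beta^2$, and mean of norm at most $\beta$. Bernstein's inequality in Hilbert space \cite{Pi} gives $\tilde\E e^{c|X|/\beta}\le C$, and the second claim follows.
\end{proof}

The proof of the next lemma follows the estimates for random submatrices in \cite{RV}.

\begin{lem}\label{lem:orth}
Let $\Phi_1,\dots,\Phi_m$ be i.i.d.\ symmetric matrices of rank at most $r$, with $0\le\Phi_j\le2\Id$ and $m\E\Phi_1\le\alpha\Id$ for some $\alpha\le1$. Then for every random vector $\Delta$, which may depend on the $\Phi_j$,
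\[
\E\sum_j\min\left(|\Phi_j\Delta|^2,k^2\right)\le4\E|\Delta|^2+Ck^2r^2\sqrt\alpha\,m .
\]
\end{lem}

\begin{proof}
Let $y_j$ be the point of $kD$ nearest to $\Phi_j\Delta$, and put $\Omega=\sum_{j\ne l}\langle\Phi_jy_j,\Phi_ly_l\rangle$. Then
\[
\sum|y_j|^2\le\Big\langle\sum\Phi_jy_j,\Delta\Big\rangle\le\frac18\Big|\sum\Phi_jy_j\Big|^2+2|\Delta|^2\le\frac12\sum|y_j|^2+\frac\Omega8+2|\Delta|^2,
\]
so it is enough to bound $\E\Omega$. Write $\Phi_j=\sum_{q\le r}e_{jq}\otimes e_{jq}$. Then $|e_{jq}|^2\le2$, $\E e_{jq}\otimes e_{jq}\le\frac\alpha m\Id$, and $\Phi_jy_j$ is a combination of the $e_{jq}$ with coefficients bounded by $\sqrt2k$. A sum over $j\neq l$ is four times the average, over all $J\subseteq\{1,\dots,m\}$, of the sums over $j\in J$, $l\notin J$. So we fix $J,q,q'$, write $e_j=e_{jq}$ and $e'_l=e_{lq'}$, and have to show that
\[
\E\sup_{y\in\Theta}\sum_{j\in J}|\langle e_j,y\rangle|\le C\sqrt\alpha\,m,\qquad\text{where }\Theta=\sum_{l\notin J}[-e'_l,e'_l].
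\]
For any fixed bounded set $\Theta$, symmetrization and the contraction principle give
\[
\E\sup_{y\in\Theta}\sum_{j\in J}|\langle e_j,y\rangle|\le\sqrt{\alpha m}\sup_{y\in\Theta}|y|+2\E\sup_{y\in\Theta}\Big\langle\sum_{j\in J}\pm e_j,y\Big\rangle
\]
with independent random signs. Applied to the $e'_l$ and the unit ball, this shows that the expected radius of our set $\Theta$ is at most $4\sqrt m$. Now apply it to $\Theta$ itself, conditionally on the $e'_l$. The last term is $2\sum_l\E|\langle\sum\pm e_j,e'_l\rangle|\le2m\sqrt{2\alpha}$, and we are done.
\end{proof}

For the rest of the section we work under the assumptions of proposition \ref{prop:inverse}. We take a small $\eps>0$ and set
\[
\rho=\eps^{16},\qquad k_0=\eps^{-5},\qquad\beta=k^{-22},\qquad\delta=k^{-400}.
\]
By $o(1)$ we mean a quantity which tends to $0$ with $\eps$, uniformly in all other parameters. Let $\mu$ be the law of $x$, and let $\mathbf x=(x_1,\dots,x_m)$.

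At most $m$ eigenvalues of $\E\xi\otimes\xi$ exceed $1/m$, and our assumptions pass to orthogonal projections of $\xi$. So at a cost of $m$ in the codimension we may assume that $m\E\xi\otimes\xi\le\Id$. The matrix Chernoff inequality \cite[Theorem 5.1.1]{Tr} then gives $\E\|\sum_{j\le m}x_j\otimes x_j\|\le2+k^2\log n\le2k^3$. Hence, if $A$ is a random matrix and the law of $(A,\mathbf x)$ is invariant under permutations of $\mathbf x$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:HS}
\E|Ax_1|=\frac1m\E\sum_j|Ax_j|\le\left(\frac{2k^3}m\,\E\|A\|_\HS^2\right)^{1/2}.
\end{equation}

We now construct the regrouping and the projections $Q(z)$.

\begin{lem}\label{lem:coupling}
There exist a subspace $F$ of codimension at most $6k^{414}m$, orthogonal projections $Q(z)$ of rank at most $k^{45}$ onto subspaces of $F$, and a coupling of $\mathbf x$ with $\mathbf z\sim\mu^m$ which is invariant under separate permutations of $\mathbf x$ and of $\mathbf z$, such that:
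\begin{enumerate}
\item $\MI(x_1;\mathbf z)\le5h$ and $\E|\sum x_j-\sum z_i|^2=o(1)m$.
\item $m\E(P_Fx)^{\otimes2}\le\delta\Id$ and $m\E Q(x)\le k^{40}\delta\Id$.
\item If $\Pi$ is the projection onto the sum of the ranges of $Q(z_1),\dots,Q(z_m)$, then $\E|(P_F-\Pi)x_1|^2=o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: recovering the sums from noise.} Let $p\in\{m,N\}$, and note that $\E|W_p|^4\le pk^2+3p^2\le4p^2$. Take $V$ from the definition of compressibility, and replace it by $0$ on the event $|W_p-V|>\eps^8\sqrt p$, which has probability at most $\eps^8$. After this change
\begin{equation}\label{eq:V}
H(V)\le2hp,\qquad\E|W_p-V|^2\le3\eps^4p .
\end{equation}
Let $\mathcal K_p$ be the convex hull of $0$ and of all $y$ with $|y|^2\le p/\eps$ and $\PP(V=y)\ge e^{-2hp/\eps}$. There are at most $e^{2hp/\eps}$ such points, and $\PP(V\notin\mathcal K_p)\le C\eps$ by Markov's inequality. Therefore
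\[
w(\mathcal K_p)\le3p\sqrt h/\eps,\qquad\E\dist(W_p,\mathcal K_p)^2\le C\sqrt\eps\,p .
\]
Let $\pi_p$ be the nearest point map onto $\mathcal K_p$, and put $\sigma=\eps^2/\sqrt h\ge1/k$. For $y\in\mathcal K_p$ we have $|\pi_p(y+\sigma g)-y|^2\le\sigma\langle g,\pi_p(y+\sigma g)-y\rangle$, and the right hand side has mean at most $\sigma w(\mathcal K_p)\le3\eps p$. As $\pi_p$ is $1$-Lipschitz, we conclude that
\begin{equation}\label{eq:denoise}
\E|\pi_p(W_p+\sigma g)-W_p|^2=o(1)p .
\end{equation}

\emph{Step 2: the coupling.} Let $Y=(Y_1,Y_2)$, where $Y_b=W_m+\sigma g_b$ and $g_1,g_2$ are independent Gaussian vectors. Let $\mathbf z$ be a conditionally independent copy of $\mathbf x$ given $Y$. Then $(\mathbf z,Y)$ has the same law as $(\mathbf x,Y)$, and the permutation invariance is clear. By \eqref{eq:denoise}, both $\sum x_j$ and $\sum z_i$ are close to $\pi_m(Y_1)$. By \eqref{eq:V} and the formula for the relative entropy of two Gaussians,
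\[
\MI(\mathbf x;\mathbf z)\le\MI(W_m;Y)\le H(V)+\sigma^{-2}\E|W_m-V|^2\le5hm .
\]
The $x_j$ are independent, so $\sum_j\MI(x_j;\mathbf z)\le\MI(\mathbf x;\mathbf z)$. This proves (i).

\emph{Step 3: the derivative of $\pi_N$ almost fixes every summand.} Almost everywhere, $\nabla\pi_N$ is a symmetric matrix between $0$ and $\Id$. Define
\[
J(y)=\E\nabla\pi_N(y+\sigma g)=\sigma^{-1}\E\left[\pi_N(y+\sigma g)\otimes g\right],\qquad J_0=\E J(W_N).
\]
The second formula for $J$ and Bessel's inequality show that
\begin{equation}\label{eq:J}
\tr J(y)\le w(\mathcal K_N)/\sigma\le k^2N,\qquad\|J(y)-J(y')\|_\HS\le k|y-y'| .
\end{equation}
Let $\psi=\langle(\Id-J(W_N))\xi_1,\xi_1\rangle$, so $0\le\psi\le|\xi_1|^2$. We integrate by parts in $u_1$, and then use symmetry and \eqref{eq:denoise}:
\begin{align*}
\E\frac{1-u_1^2}2\psi&=\E\langle W_N-\pi_N(W_N+\sigma g),x_1\rangle\\
&=\frac1N\E\langle W_N-\pi_N(W_N+\sigma g),W_N\rangle=o(1).
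\end{align*}
For every $0<t<1$ the event $1-u_1^2\le t$ contributes at most $t$ to $\E\psi$, so $\E\psi=o(1)$.

Now define $T(y)=\E\nabla\pi_N(y+x_{m+1}+\dots+x_N)$ and $T_b=T(Y_b)$. Since $0\le T_b\le\Id$, we get for $b=1,2$
\begin{equation}\label{eq:fix}
\E|(\Id-T_b)x_1|^2\le\E\langle(\Id-T_b)x_1,x_1\rangle\le\E\psi=o(1).
\end{equation}

\emph{Step 4: the derivative is almost additive.} Put $R(z)=\E[J(W_N)\mid x_1=z]-J_0$. Then $\E R(x)=0$, and $\|R\|_\HS\le2k^2$ by \eqref{eq:J}. The matrix $\bar T=\E[T_b\mid\mathbf z]$ is the conditional expectation of $J(W_N)$ given that its first $m$ summands are $z_1,\dots,z_m$. In the Hoeffding decomposition of a symmetric function of $N$ independent variables, such a conditioning keeps a fraction $\binom md/\binom Nd\le k^{-10d}$ of the squared norm of the part of degree $d$. Since $\|J\|_\HS^2\le\tr J\le k^2N$, we get
\begin{equation}\label{eq:additive}
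\bar T=J_0+\sum_{i\le m}R(z_i)+\Xi,\qquad\E\|\Xi\|_\HS^2\le k^{-20}k^2N=k^{-8}m .
\end{equation}

The matrix $J_0+N\E(R(x)^2+x\otimes x)$ has trace at most $6k^4N$. Let $F$ be the span of its eigenvectors with eigenvalues at most $\delta$. Then $F$ has the required codimension. Put $R_F=P_FRP_F$, so that $\E R_F^2\le\frac\delta N\Id$. Let $Q(z)$ be the spectral projection of $R_F(z)$ corresponding to the eigenvalues of modulus at least $k^{-20}$. Then $Q\le k^{40}R_F^2$, and the rank bound and (ii) follow.

We claim that the remaining part $R_-=(\Id-Q)R_F$ is negligible. Let $Z_j=R_-(x_j)-\E R_-$. Then $\|Z_j\|\le2k^{-20}$, $\E Z_j^2\le\frac\delta N\Id$ and $\E\tr Z_j^2\le4k^4$, so
\[
\E\tr\Big(\sum_{j\le N}Z_j\Big)^4\le N\E\tr Z_1^4+3N^2\tr(\E Z_1^2)^2\le28k^{-36}N .
\]
We have $\E\|R_-\|_\HS^2=\E\tr(R_-R)=\E\tr(Z_1J(W_N))$. By symmetry, H\"older's inequality and $\tr J^{4/3}\le k^2N$,
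\[
\E\|R_-\|_\HS^2\le\frac1N(k^2N)^{3/4}(28k^{-36}N)^{1/4}\le3k^{-15/2}.
\]
Moreover, $\E R_-=-\E QR_F$ lies between $\pm k^{20}\E R_F^2$, so $\|\E R_-\|_\HS^2\le4k^{44}\delta/N$. Together these give
\begin{equation}\label{eq:diffuse}
\E\Big\|\sum_{i\le m}R_-(z_i)\Big\|_\HS^2\le4k^{-15/2}m .
\end{equation}

\emph{Step 5: proof of (iii).} The projection $\Lambda=P_F-\Pi$ is a function of $\mathbf z$, and $\Lambda R(z_i)\Lambda=\Lambda R_-(z_i)\Lambda$. Also $\|\Lambda J_0\Lambda\|_\HS^2\le\delta k^2N$. Given $\mathbf z$, the matrices $T_1$ and $T_2$ are independent, and $T_b^2\le T_b$. Hence by \eqref{eq:additive} and \eqref{eq:diffuse}
\[
\E\|T_1\Lambda T_2\|_\HS^2=\E\tr(\Lambda T_1^2\Lambda T_2^2)\le\E\|\Lambda\bar T\Lambda\|_\HS^2\le k^{-7}m .
\]
By \eqref{eq:HS}, $\E|T_1\Lambda T_2x_1|\le2k^{-2}$. Finally,
\[
|\Lambda x_1|^2\le|x_1|\left(|(\Id-T_1)x_1|+|(\Id-T_2)x_1|+|T_1\Lambda T_2x_1|\right).
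\]
We use \eqref{eq:fix} and $\E|x_1|^2\le1$ for the first two terms, and $|x_1|\le k$ for the third.
\end{proof}

Next we rebuild $x$ from a few members of two regroupings. Errors will be measured by
\[
\|X\|_*=\left(\E\min(|X|^2,k^2)\right)^{1/2}.
\]
This quantity satisfies the triangle inequality, as well as $\|X\|_*^2\le k\E|X|$ and $\|X\|_*^2\le k^2\PP(X\ne0)$.

\begin{lem}\label{lem:rebuild}
Let $\mathbf z$ and $\mathbf z'$ be conditionally independent given $x$, with both $(x,\mathbf z)$ and $(x,\mathbf z')$ distributed like $(x_1,\mathbf z)$ in lemma \ref{lem:coupling}. Then there are sets of indices $I,I'$, determined by $(x,\mathbf z,\mathbf z')$, each of size at most $k^5$ and of expected size at most $6h/\log k$, such that
\[
\Big\|P_Fx-\sum_{i\in I}\sum_{l\in I'}Q(z_i)z'_l\Big\|_*=o(1).
\]
\end{lem}

\begin{proof}
Write $Q_i=Q(z_i)$ and $\Omega=\sum_{i\ne l}\tr(Q_iQ_l)$, so that $\E\Omega\le k^{85}\delta m$. Since $\tr\Pi\le\sum\tr Q_i$,
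\begin{equation}\label{eq:almost-proj}
\Big\|\sum Q_i-\Pi\Big\|_\HS^2=\Omega-\sum\tr Q_i+\tr\Pi\le\Omega .
\end{equation}
By \eqref{eq:HS} and lemma \ref{lem:coupling}(iii) we get $\|P_Fx-\sum_iQ_ix\|_*=o(1)$. Apply lemma \ref{lem:few} with $y=x$ and $v=Q(z)x$; its assumptions follow from lemma \ref{lem:coupling}(ii). The set $I_0=\{i:|Q_ix|>\beta\}$ then has expected size at most $6h/\log k\le6k$, and $\|\sum_{i\notin I_0}Q_ix\|_*=o(1)$.

Let $d(z)=m\PP(1\in I_0\mid z_1=z)$, so that $\E d(z_1)=\E|I_0|\le6k$. Call an index $i$ \emph{bad} if $d(z_i)>k^{150}$, or if $\tr(Q_iQ_l)>k^{-10}$ for some $l\ne i$. The expected number of bad indices is at most $6k^{-149}m+k^{10}\E\Omega\le7k^{-149}m$. Hence $A=\sum_{i\text{ bad}}Q_i$ satisfies
\[
\E\|A\|_\HS^2\le k^{45}\cdot7k^{-149}m+\E\Omega\le8k^{-104}m .
\]
If $I_0$ contains a bad index then $k|Ax|\ge\langle Ax,x\rangle>\beta^2$. By \eqref{eq:HS} this has probability at most $4k^{-5}$.

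Let $I=I_0$ if $|I_0|\le k^5$ and $I_0$ has no bad index, and let $I=\emptyset$ otherwise. Then $\PP(I\ne I_0)\le Ck^{-4}$, so $\Phi=\sum_{i\in I}Q_i$ satisfies
\begin{equation}\label{eq:Phi}
\|P_Fx-\Phi x\|_*=o(1).
\end{equation}
The range of $\Phi$ lies in $F$ and has dimension at most $k^{50}$. Applying \eqref{eq:almost-proj} to the indices in $I$ we see that $\Phi\le2\Id$. Moreover $\E\Phi\le k^{150}\E Q(x)$ by the definition of $d$, so $m\E\Phi\le k^{-210}\Id$.

The triple $(x,\Phi,\mathbf z')$ can be realized as follows. Couple $\mathbf x$ and $\mathbf z'$ as in lemma \ref{lem:coupling}. Independently for each $j$, sample $\Phi_j$ from the conditional law of $\Phi$ given $x=x_j$. Then take $(x_1,\Phi_1,\mathbf z')$. With $\Delta=\sum z'_l-\sum x_j$ we have
\[
\Phi_1\sum_lz'_l-\Phi_1x_1=\Phi_1\Delta+\Phi_1\sum_{j\ge2}x_j .
\]
By independence the last term has second moment at most $4k^{50}\delta$. The $\Phi_j$ are i.i.d., so symmetry and lemma \ref{lem:orth} give
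\[
\|\Phi_1\Delta\|_*^2\le\frac4m\E|\Delta|^2+Ck^{2+100-105}=o(1).
\]
Together with \eqref{eq:Phi} this shows that $\|P_Fx-\Phi\sum_lz'_l\|_*=o(1)$.

Finally we apply lemma \ref{lem:few} to $\mathbf z'$, with $y=(x,\Phi)$ and $v=\Phi z$. Here $\MI(y;\mathbf z')=\MI(x;\mathbf z')\le5h$, $m\int|v|^2d\mu\le4k^{50}\delta$, and the truncated mean vanishes because $\mu$ is symmetric. Let $I'=\{l:|\Phi z'_l|>\beta\}$ if this set has at most $k^5$ elements, and let $I'=\emptyset$ otherwise. The second case has probability at most $6k^{-4}$, and the lemma follows.
\end{proof}

It remains to draw the $z_i$ from a fixed list. For this we use the Poisson sampling method of C. T. Li and A. El Gamal \cite{LE}.

\begin{proof}[Proof of proposition \ref{prop:inverse}]
Consider a Poisson process on $\R^n\times(0,\infty)$ with intensity $\mu\otimes dt$, and a probability density $f$ with respect to $\mu$. Select the point $(z,t)$ which minimizes $t/f(z)$. By the mapping theorem $z$ has law $f\mu$, and $t/f(z)$ is a standard exponential variable independent of $z$.

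Take $2m$ independent processes of this kind, independent of $x$, and call their points \emph{labels}. Given $x$, we select $(z_1,t_1),\dots,(z_m,t_m)$ in turn from the first $m$ processes, using the conditional density $f_i$ of $z_i$ given $x,z_1,\dots,z_{i-1}$. We select $\mathbf z'$ in the same way from the other $m$ processes. This realizes the law in lemma \ref{lem:rebuild}.

Give a label $(z,t)$ the weight $\omega=\log k+2\log^+t$. By the chain rule, $\sum_i\E\log f_i(z_i)=\MI(x;\mathbf z)\le5h$. The function $\log r-1+1/r$ is nonnegative and at least $\log^+r-1$, and $\E[1/f_i(z_i)]\le1$. The exponential variables are independent of $(x,\mathbf z,\mathbf z')$. Therefore
\[
\E\left[\mathbf 1_{i\in I}\log^+t_i\right]\le\E\log f_i(z_i)+2\PP(i\in I).
\]
Summing over $i$, and arguing in the same way for $I'$, we see that the labels indexed by $I$ and $I'$ have expected total weight at most $44h$.

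Put $B(z)=Q(z)+(P_Fz)^{\otimes2}$, and join two labels $(z,t)$ and $(z',t')$ by an edge if $\tr(B(z)B(z'))>\beta^2$. By lemma \ref{lem:coupling}(ii), for fixed $z$ the set of such $z'$ has $\mu$-measure at most $4k^{129}\delta/m\le1/m$. The atoms of our dictionary are indexed by the finite connected sets $\mathcal C$ of labels. We set
\[
a(\mathcal C)=\sum Q(z)z',
\]
where $z$ runs over the labels of $\mathcal C$ from the first $m$ processes, and $z'$ over those from the other $m$. The weight $\omega(\mathcal C)$ is the sum of the weights of the labels in $\mathcal C$. Every connected set has a spanning tree, and $\int_0^\infty e^{-\omega}dt=2/k$ for a single label. So by Cayley's formula and the moment formula for Poisson processes,
\[
\E\sum_{\mathcal C}e^{-\omega(\mathcal C)}\le\sum_{q\ge1}\frac{q^{q-2}}{q!}\left(\frac{4m}k\right)^qm^{-(q-1)}\le\frac{Cm}k .
\]

Split the labels indexed by $I$ and $I'$ into the connected components of the graph which they induce. Let $\A(x)$ be the corresponding atoms, and let $\hat x$ be their sum. Labels in different components satisfy $|Q(z)z'|\le\beta$ and $\|Q(z)Q(z')\|\le\beta$. Hence $\hat x$ differs from the double sum in lemma \ref{lem:rebuild} by at most $k^{10}\beta$, and
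\[
\sum_{a\in\A(x)}|a|^2\le|\hat x|^2+k^{20}k^2\beta=|\hat x|^2+1 .
\]
If $|P_Fx-\hat x|>|P_Fx|$ we replace $\A(x)$ by the empty family. After this change
\[
|P_Fx-\hat x|\le|x|,\qquad\E|P_Fx-\hat x|^2=o(1),\qquad\sum_{a\in\A(x)}|a|^2\le4|x|^2+1 .
\]

Now recall that $x=u\xi$, and condition on $u$ and on the Poisson processes. Consider the conditional expectations of $|P_Fx-\hat x|^2$, of the total weight of $\A(x)$, and of $\sum_{\mathcal C}e^{-\omega(\mathcal C)}$. Since $\PP(u\ge\frac12)=\frac14$, there is an outcome with $u\ge\frac12$ for which each of the three is at most $16$ times its mean. Fix this outcome and divide all atoms by $u$. If $\eps$ is small enough in terms of $\theta$, we obtain the proposition with $C_0=16\cdot44$.
\end{proof}

\section{Decomposition of the polar body}\label{sec:structure}

To pass from mean width to compressibility we use the majorizing measure theorem of M. Talagrand \cite{Ta}:

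\begin{thm*}
For every compact $S\subseteq\R^n$ there are sets $T_0,T_1,\ldots$ with $|T_l|\le2^{2^l}$, such that $\sum_l2^{l/2}\dist(y,T_l)\le Cw(S)$ for every $y\in S$.
\end{thm*}

We first decompose half of the points of any finite subset of $K^\circ$, by applying proposition \ref{prop:inverse} at smaller and smaller scales.

\begin{lem}\label{lem:half}
Let $n$, $K$ and $k$ be as in theorem \ref{thm:structure}, and let $\mathcal S\subseteq K^\circ$ be finite. Then there are a subspace $E$ and finitely many vectors $v_j\in D$ with
\[
\dim E\le\frac{n\log k}{k^5},\qquad\sum_jk^{-1/|v_j|^2}\le\frac{n\log k}{k^5},
\]
such that at least half of the points of $\mathcal S$ lie in $C\conv\{\pm v_j\}+(D\cap E)+2k^{-1/4}D$.
\end{lem}

\begin{proof}
Put $C_1=3C_0+1$ and $\theta=1/(2\sqrt{1+C_1})$, and take $\rho$ from proposition \ref{prop:inverse}. These are universal constants. Let $m=\lfloor n/k^{420}\rfloor$ and $N=k^{10}m$. Let $s$ be uniform on $\mathcal S$, so $|s|\le1$, and let $W_p=\sum_{j\le p}u_js_j$ be the corresponding sums.

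Fix $p\in\{m,N\}$. We have $W_p\in pK^\circ$. Its radial retraction $\tilde W_p$ to the ball $k\sqrt pD$ lies in $pK^\circ\cap k\sqrt pD$, and $\E|W_p-\tilde W_p|\le\sqrt p/k$. By lemma \ref{lem:regular}(i) with $\lambda^2=\log(k^2n/p)$,
\[
w(pK^\circ\cap k\sqrt pD)\le Cp\sqrt{\log k}.
\]
Apply Talagrand's theorem to this set. The numbers $d_l=\E\dist(\tilde W_p,T_l)/\sqrt p$ satisfy $\sum2^{l/2}d_l\le C\sqrt{p\log k}$. For an integer $t\ge0$, let $l_p(t)$ be the least $l$ with $d_l\le\rho\theta^t/2$. If $l\ge1$, the sum of $\rho\theta^t/2$ over all $t$ with $l_p(t)=l$ is at most $2d_{l-1}$. It follows that the numbers
\[
b_t=1+\frac{2^{l_m(t)}}m+\frac{2^{l_N(t)}}N
\]
satisfy $\sum_t\theta^t\sqrt{b_t}\le C\sqrt{\log k}$. Define $h_t=b_t+C_1\sum_{r<t}h_r$. Then $h_t\le\sum_{r\le t}(1+C_1)^{t-r}b_r$, so by our choice of $\theta$
\begin{equation}\label{eq:scales}
\sum_t\theta^t\sqrt{h_t}\le2\sum_t\theta^t\sqrt{b_t}\le C\sqrt{\log k}.
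\end{equation}
Let $\tau$ be the first integer with $\theta^\tau<k^{-1/4}$. Then $\tau\le\log k$, and \eqref{eq:scales} shows that $h_t\le k$ for $t<\tau$.

We construct by induction subspaces $\R^n=F_0\supseteq\dots\supseteq F_\tau$ and functions $y_0,\dots,y_{\tau-1}$ of $s$, such that the remainders
\[
e_t=P_{F_t}\Big(s-\sum_{r<t}y_r\Big)
\]
satisfy $|e_t|\le1$ and $\E|e_t|^2\le\theta^{2t}$. At step $t<\tau$ we apply proposition \ref{prop:inverse} inside $F_t$, with $\xi=\theta^{-t}e_t$ and $h=h_t$. It gives a subspace $F_{t+1}$, a dictionary $\A_t$, and subfamilies $\A_t(s)$ with sum $\hat\xi$, and we put $y_t=\theta^t\hat\xi$. Part (i) of the proposition gives the bounds on $e_{t+1}$.

We have to check that $\xi$ is $(p,\rho,h_t)$-compressible. Let $V_0$ be a point of $T_{l_p(t)}$ nearest to $\tilde W_p$, let $\tilde u_j$ be the multiple of $1/k$ nearest to $u_j$, and set
\[
V=P_{F_t}\Big(V_0-\sum_{r<t}\sum_{j\le p}\tilde u_jy_r(s_j)\Big).
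\]
The rounding creates the error $\sum_j(u_j-\tilde u_j)(P_{F_t}s_j-e_t(s_j))$, whose terms are independent, centered, and of norm at most $2/k$. Hence
\[
\E\Big|\sum_{j\le p}u_je_t(s_j)-V\Big|\le\Big(\frac{\rho\theta^t}2+\frac3k\Big)\sqrt p\le\rho\theta^t\sqrt p .
\]
For each $r<t$, the vector $\sum_j\tilde u_jy_r(s_j)$ is determined by the multiset of pairs $(a,\tilde u_j)$, where $j\le p$ and $a\in\A_r(s_j)$. Give such a pair the length $3\omega(a)$. The sum of $e^{-\text{total length}}$ over all finite multisets is
\[
\prod_{a\in\A_r}\left(1-e^{-3\omega(a)}\right)^{-(2k+1)}\le\exp\left(2(2k+1)k^{-2}m\right)\le e^m .
\]
By Gibbs' inequality the entropy of our multiset is at most $3C_0h_rp+m\le C_1h_rp$. Since $H(V_0)\le b_tp$ we get $H(V)\le h_tp$, as required.

At the end of the induction we write $F=F_\tau$ and $E=F^\perp$, so $\dim E\le\tau k^{415}m$. To every nonzero atom $a$ which was used we attach the vector
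\[
v_a=\sqrt{\frac{\log k}{\omega(a)}}\cdot\frac{P_Fa}{|a|}\in D .
\]
Then $\sum k^{-1/|v_a|^2}\le\sum e^{-\omega(a)}\le\tau m$, and
\[
s=P_Es+e_\tau+\sum_{t<\tau}\ \sum_{a\in\A_t(s)}\theta^t|a|\sqrt{\frac{\omega(a)}{\log k}}\;v_a .
\]
By Cauchy--Schwarz, part (ii) of the proposition and \eqref{eq:scales}, the expected sum of the coefficients of the $v_a$ is at most $\sum_t\theta^t\sqrt{8C_0h_t/\log k}\le C$. Also $\E|e_\tau|^2\le k^{-1/2}$. Markov's inequality finishes the proof.
\end{proof}

We can now prove:

\begin{repC}
Let $n$ be large enough, let $K\subseteq\R^n$ be regular, and let $k$ be an integer with $\log^4n\le k\le n^{1/500}$. Then $K^\circ\subseteq C\conv\{\pm v_j\}+(D\cap E)+S_0$, where $v_j\in D$, both $\sum_jk^{-1/|v_j|^2}$ and $\dim E$ are at most $n/k^4$, and $S_0$ is a symmetric subset of $\frac C{\sqrt{\log n}}D$ with $w(S_0)\le C\sqrt{\log n}$.
\end{repC}

\begin{proof}
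Put $r=1/\sqrt{\log n}$. By lemma \ref{lem:regular}(i) and Sudakov's inequality, $K^\circ$ contains an $r$-net $\mathcal S$ with $\log|\mathcal S|\le C\log^2n$. Apply lemma \ref{lem:half} to $\mathcal S$, then to the points which were not covered, and so on. The net is exhausted after at most $C\log^2n\le k/\log k$ rounds. We collect the vectors $v_j$ from all rounds and let $E$ be the sum of the subspaces.

Every point of $\mathcal S$ leaves a remainder of norm at most $2k^{-1/4}\le2/\log n$. The set $\mathcal R$ of these remainders and their negatives has at most $2|\mathcal S|$ points, so $w(\mathcal R)\le C$. Since $K^\circ\subseteq\mathcal S+(2K^\circ\cap rD)$, we may take $S_0=\mathcal R+(2K^\circ\cap rD)$.
\end{proof}

\section{Volume ratio estimate}\label{sec:vr}

We need two more known results. The first is Chevet's inequality, and the second is the Gaussian correlation inequality of T. Royen \cite{Roy}.

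\begin{thm*}
If $S\subseteq rD$ and $S'\subseteq r'D$ are symmetric sets, then
\[
\E\sup_{s\in S,\,t\in S'}\langle\Gamma s,t\rangle\le C\left(r\,w(S')+r'\,w(S)\right).
\]
\end{thm*}

\begin{thm*}
If $B_1,\dots,B_q\subseteq\R^d$ are closed, convex and origin-symmetric, then $\gamma_d(\bigcap B_i)\ge\prod\gamma_d(B_i)$.
\end{thm*}

\begin{repB}
Let $n\ge16$ and let $K,L\subseteq\R^n$ be regular. Then for every $\lambda\ge\sqrt{\log\log n}$
\[
\PP\left(\|\Gamma\|_{K,L}\le C\lambda\right)\ge\exp\left(-n^2e^{-\lambda^2}\right).
\]
\end{repB}

\begin{proof}
Let $k=\lceil e^{4\lambda^2}\rceil\ge\log^4n$. Assume first that $k>n^{1/500}$, or that $n$ is bounded by a universal constant. Then $\lambda\ge c\sqrt{\log n}$, so $\E\|\Gamma\|_{K,L}\le C\lambda$ by Chevet's inequality and lemma \ref{lem:regular}(i). The norm is $1$-Lipschitz, so it exceeds its mean by $2\lambda$ with probability at most $e^{-2\lambda^2}$, which is enough.

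Otherwise we apply theorem \ref{thm:structure} to $K$ and to $L$, and obtain $v_j,E,S_0$ and $v'_l,E',S'_0$. Consider the following conditions on $\Gamma$, each of which defines a closed symmetric convex set.
\begin{enumerate}
\item $\Gamma v_j\in2\sqrt{\log k}\,L$ for each $j$, and $\Gamma^{T}v'_l\in2\sqrt{\log k}\,K$ for each $l$. Since $\Gamma v_j$ is distributed like $|v_j|g$, lemma \ref{lem:regular}(ii) shows that the $j$-th condition has probability at least $\exp(-Ck^{-1/|v_j|^2}n\log n)$. The same holds for $v'_l$.
\item $|\langle\Gamma v_j,v'_l\rangle|\le2\sqrt{\log k}$ for each pair $j,l$. This fails with probability at most $k^{-2/(|v_j|^2|v'_l|^2)}\le k^{-1/|v_j|^2}k^{-1/|v'_l|^2}$.
\item $\|\Gamma P_E\|_\HS\le1$, and $\|P_{E'}\Gamma\|_\HS\le1$. Each involves at most $n^2/k^4$ independent Gaussians, and holds if all of them are at most $1/n$ in absolute value. So each has probability at least $(c/n)^{n^2/k^4}$.
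\item $\langle\Gamma s,t\rangle\le C$ for all $s\in S_0$ and $t\in S'_0$. By Chevet's inequality this has probability at least $\frac12$.
\end{enumerate}
By the correlation inequality, all of the conditions hold together with probability at least
\[
\frac12\exp\left(-\frac{Cn^2\log n}{k^4}\right)\ge\exp\left(-\frac{n^2}k\right)\ge\exp\left(-n^2e^{-\lambda^2}\right).
\]

Assume that they hold, and let $s\in K^\circ$ and $t\in L^\circ$. Write $s=s_1+s_0$ with $s_1\in C\conv\{\pm v_j\}+(D\cap E)$ and $s_0\in S_0$, and similarly $t=t_1+t_0$. Then
\[
\langle\Gamma s,t\rangle=\langle\Gamma s_1,t\rangle+\langle\Gamma s,t_1\rangle-\langle\Gamma s_1,t_1\rangle+\langle\Gamma s_0,t_0\rangle .
\]
The first two terms are controlled by (i) and (iii), the third by (ii) and (iii), and the last by (iv). Each is at most $C\sqrt{\log k}\le C'\lambda$ in absolute value, so we are done.
\end{proof}

To deduce the volume ratio estimate we must find, in this event of small probability, a matrix with a large determinant.

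\begin{repA}
For every $n\ge3$ and all convex bodies $K,L\subseteq\R^n$,
\[
\vr(K,L)\le C\sqrt{n\log\log n}.
\]
\end{repA}

\begin{proof}
By John's theorem we may assume that $n$ is large. After translations we have $0\in L$ and $|K\cap(-K)|\ge2^{-n}|K|$, and by the Rogers--Shephard inequality $|L-L|\le4^n|L|$. Replacing $K$ by $K\cap(-K)$ and $L$ by $L-L$, we may therefore assume that both bodies are symmetric. By proposition \ref{prop:regular} we may also assume that $K$ and $L^\circ$ are regular and have volume at most $C^n$. The Bourgain--Milman inequality then gives $|L|^{1/n}\ge c/n$.

Take $\lambda=\sqrt{2\log\log n}$. By theorem \ref{thm:chevet},
\begin{equation}\label{eq:small}
\PP(\Gamma L\subseteq C\lambda K)\ge\exp\left(-n^2/\log^2n\right).
\end{equation}
Let $q=\lceil n/\log n\rceil$, and let $X$ be the $(n-q)$-dimensional volume of the parallelepiped spanned by the first $n-q$ columns of $\Gamma$. By the Gram--Schmidt process $X=\prod_{d=q+1}^n\chi_d$, where the $\chi_d$ are independent and $\chi_d$ is the length of a standard Gaussian vector in $\R^d$. For $d>q$ we have $\E\chi_d^{-q/2}\le(C/\sqrt d)^{q/2}$. So by Markov's inequality, outside an event of probability $e^{-q(n-q)/2}$,
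\[
X\ge\prod_{d=q+1}^nc\sqrt d\ge(c'\sqrt n)^n .
\]
The exceptional probability is smaller than the one in \eqref{eq:small}. Hence there is a matrix $Z$ with $ZL\subseteq C\lambda K$, whose $n-q$ largest singular values have product at least $(c'\sqrt n)^n$.

Let $U$ be the orthogonal factor in the polar decomposition of $Z$. Then $UL\subseteq D\subseteq K$, and passing from $Z$ to $Z+U$ increases every singular value by $1$. Therefore $(Z+U)L\subseteq C'\lambda K$ and $|\det(Z+U)|^{1/n}\ge c'\sqrt n$, which gives
\[
\vr(K,L)\le\frac{C'\lambda\,|K|^{1/n}}{c'\sqrt n\,|L|^{1/n}}\le C\sqrt{n\log\log n}.\qedhere
\]
\end{proof}

\begin{rem*}
The proof also bounds the volume of the unit ball in a space of operators. The Gaussian density is at most $1$, so \eqref{eq:small} and linear invariance give, for all symmetric $K$ and $L$,
\[
\left|\{Z:\ ZL\subseteq K\}\right|^{1/n^2}\ge\frac{c}{n\sqrt{\log\log n}}\left(\frac{|K|}{|L|}\right)^{1/n}.
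\]
The cube and the cross-polytope show that this is optimal up to the factor $\sqrt{\log\log n}$.

This factor appears because Chevet's inequality only disposes of vectors of length about $1/\sqrt{\log n}$ or less. We therefore have to run the decomposition down to that scale, which forces $k$ to be at least a power of $\log n$. We do not know whether theorem \ref{thm:chevet} holds for all $\lambda\ge1$.
\end{rem*}

\end{document}
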